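\documentclass[a4paper,11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Lower Bound of $(1.38-o(1))\,n\log_2 n$\\ for the Bose--Nelson Sorting Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every sorting network on $n\ge 2$ channels has at least
$1.38\,n\log_2 n-\frac12 n\log_2\log_2 n-3n$ comparators.
The best previous leading constant, $1.12$, was obtained in 1995 by Kahale, Leighton, Ma, Plaxton, Suel and Szemer\'edi.
Our bound is a special case of an inequality for arbitrary comparator networks, which bounds the size in terms of the entropy of the ranks at the outputs.
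We derive it from two potentials on the wires of a network, by showing that a comparator can make progress on one of them only by giving up progress on the other.
In the general inequality, the constant $1.38$ cannot be replaced by $1.795$.
The proofs need no computer.
\end{abstract}

\section{Introduction}\label{sec:intro}

A sorting network sorts $n$ values by a sequence of compare-exchange operations that is chosen before the values are known.
The Bose--Nelson sorting problem \cite{BN} asks for the least number $s(n)$ of operations, or comparators, in such a network.
Counting permutations gives $s(n)\ge\log n!=n\log n-O(n)$, where $\log$ denotes the binary logarithm.
The construction of Ajtai, Koml\'os and Szemer\'edi \cite{AKS} gives $s(n)=O(n\log n)$, with a very large constant.

Few exact values are known.
Floyd and Knuth \cite{FK} settled $n\le 8$, and Codish, Cruz-Filipe, Frank and Schneider-Kamp \cite{CCFS} settled $n=9$ and $n=10$.
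Harder \cite{Harder} proved $s(11)=35$ and $s(12)=39$ by a computer search built on a generalization of Van Voorhis's inequality $s(n)\ge s(n-1)+\lceil\log n\rceil$ \cite{VV}.
The following lower bounds have recently been announced \cite{Recent}. We do not rely on them.
\begin{center}
\begin{tabular}{r@{\;}c@{\;\;}rrrrrrrr}
$n$&$=$&13&14&15&16&17&18&19&20\\
$s(n)$&$\ge$&45&51&55&60&66&71&76&81
\end{tabular}
\end{center}

Van Voorhis's inequality extends each of these results to all larger $n$, but the resulting bounds have the form $n\log n-O(n)$.
Kahale, Leighton, Ma, Plaxton, Suel and Szemer\'edi \cite{KLMPSS} were the first to raise the leading constant.
By counting the comparators at which a zero meets a one, they proved $s(n)\ge(1.12-o(1))\,n\log n$, and they extended their bound to networks that sort approximately.
To our knowledge, this constant has not been improved since.

We prove that, for all $n\ge2$,
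\[
  s(n)\ \ge\ 1.38\,n\log n-\tfrac12\,n\log\log n-3n .
\]
This improves on the known lower bounds for all sufficiently large $n$.
For small $n$ it is weaker than they are, and it determines no new exact value.

In Section~\ref{sec:ranks} we apply a network to a random permutation and consider the distribution of the rank on each wire.
A comparator lowers the total entropy of these distributions by at most two bits, less a term that measures how much the distributions on its two outputs overlap.

In Section~\ref{sec:sens} we show that a large amount of overlap is unavoidable.
For this we track how many changes of a single input bit affect a wire.
Counts of this kind underlie Khrapchenko's bound for formula size \cite{Khrapchenko}, and they are also the numbers of leaves of subtrees in the tree of pruned paths used in \cite{VV,Harder}.
Our main new step, Lemma~\ref{lem:growth}, shows that these counts can grow only at comparators whose outputs overlap.

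In Section~\ref{sec:bound} we combine the two estimates into a bound for all comparator networks.
We apply it to exact and to approximate sorting, and we show how far its constant could at most be improved.

\section{Preliminaries}

\paragraph{Comparator Networks as Circuits}
We follow the terminology of \cite{Harder}.
A comparator network $c$ on the channels $[n]=\{1,\dots,n\}$ is a sequence of comparators and unconditional exchanges.
Its size $s(c)$ is the number of comparators, and it is a sorting network if it sorts every input.
We view $c$ as a circuit with one \emph{gate} for each comparator, and treat exchanges as part of the wiring.
A \emph{wire} runs from an input of the network or an output of a gate to an input of a gate or an output of the network.

When a gate is under discussion, $a$ and $b$ denote its incoming wires, $u$ denotes the outgoing wire with the larger value, and $\ell$ the one with the smaller value.
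For every real function $\Phi$ on the wires we have
\begin{equation}\label{eq:telescope}
 \sum_{\text{gates}}\bigl(\Phi(u)+\Phi(\ell)-\Phi(a)-\Phi(b)\bigr)
 =\sum_{\text{outputs }w}\Phi(w)-\sum_{\text{inputs }w}\Phi(w).
\end{equation}

\paragraph{Boolean Inputs}
We identify a Boolean input with the set $S\subseteq[n]$ of channels that hold a one, and write $f_w(S)$ for the resulting value on the wire $w$.
At each gate $f_u=f_a\vee f_b$ and $f_\ell=f_a\wedge f_b$.
Hence every $f_w$ is monotone, with $f_w(\emptyset)=0$ and $f_w([n])=1$.
The \emph{state} of $S$ at a gate is the pair $f_a(S)f_b(S)\in\{00,10,01,11\}$.

\paragraph{Entropy}
We write $H(r)=-\sum_k r(k)\log r(k)$ for the entropy of a distribution $r$, with $0\log0=0$.
For $x,y\ge0$ let
\[
  E(x,y)=(x+y)\log(x+y)-x\log x-y\log y .
\]
This is $x+y$ times the binary entropy of $x/(x+y)$, so $0\le E(x,y)\le x+y$.
The function $E$ is nondecreasing in each argument, concave, and homogeneous of degree one.
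In particular it is superadditive: $E(x+x',y+y')\ge E(x,y)+E(x',y')$.

\section{Rank Distributions}\label{sec:ranks}

Fix a comparator network $c$ on $n\ge2$ channels. It need not be a sorting network.
We measure how close it comes to sorting by how predictable the ranks at its outputs are.

\begin{definition}[Rank Distributions and Rank Information]
Apply $c$ to a uniformly random permutation of $n$ distinct values.
For a wire $w$ and $k\in[n]$, let $r_w(k)$ be the probability that $w$ holds the $k$-th largest value.
For all other integers $k$ let $r_w(k)=0$.
The \emph{rank information} of $c$ is
\[
  J(c)=\sum_{\text{outputs }w}\bigl(\log n-H(r_w)\bigr).
\]
\end{definition}

We always have $J(c)\le n\log n$, and a sorting network attains this value.
To make use of monotonicity, we express $r_w$ through Boolean inputs.

\begin{definition}[Steps]
A \emph{step} of \emph{level} $k$ is a pair $(S,T)$ with $S\subset T\subseteq[n]$, $|S|=k-1$ and $|T|=k$.
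A wire $w$ \emph{carries} this step if $f_w(S)=0$ and $f_w(T)=1$.
Writing $\pi(S)=1/\binom n{|S|}$, we define the \emph{weight} of the step as
\[
  \omega(S,T)=\frac{(k-1)!\,(n-k)!}{n!}=\frac{\pi(S)}{n-|S|}=\frac{\pi(T)}{|T|}.
\]
\end{definition}

\begin{lemma}[Ranks and Steps]\label{lem:steps}
The total weight of the steps of level $k$ carried by $w$ is $r_w(k)$.
\end{lemma}

\begin{proof}
Let $S_k$ be the set of input channels that receive the $k$ largest values.
The pair $(S_{k-1},S_k)$ equals a given step of level $k$ with probability equal to its weight.
Comparators commute with thresholding, so $f_w(S_k)=1$ exactly if $w$ holds one of the $k$ largest values.
Thus $w$ holds the $k$-th largest value exactly if it carries $(S_{k-1},S_k)$.
\end{proof}

\begin{lemma}[Conservation of Steps]\label{lem:conserve}
At each gate, a step is carried either by none of $a,b,u,\ell$, or by exactly one of $a,b$ and exactly one of $u,\ell$.
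In particular $r_a+r_b=r_u+r_\ell$.
\end{lemma}

\begin{proof}
After any prefix of $c$, the $n$ current wires hold a permutation of the input.
Passing from $S$ to $T$ therefore raises the number of ones on these wires by one.
No wire decreases, so exactly one of them carries the step.
Apply this to the prefixes ending just before and just after the gate.
Their sets of current wires differ only in that $a,b$ are replaced by $u,\ell$.
\end{proof}

\subsection{Overlap}

To lower the total entropy by two bits, a gate has to send disjoint sets of ranks to its two outputs.
We measure the failure to do so by the following quantity.
It involves a shift by one level because this is the form in which it will arise in Section~\ref{sec:sens}.

\begin{definition}[Overlap]
The \emph{overlap} of a gate $g$ is $V(g)=\sum_{k\in\mathbb Z}E\bigl(r_u(k),r_\ell(k+1)\bigr)$.
We write $V(c)$ for the sum of the overlaps of all gates of $c$.
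\end{definition}

Averaging over $m$ consecutive ranks makes the shift almost harmless.

\begin{lemma}[The Cost of Overlap]\label{lem:cost}
For every integer $m\ge1$,
\[
  2\,s(c)\ \ge\ J(c)+\Bigl(1-\frac1m\Bigr)V(c)-n\log m .
\]
\end{lemma}

\begin{proof}
Let $\bar r_w(j)=\frac1m\sum_{k=j-m+1}^{j}r_w(k)$.
This is the distribution of the rank on $w$ plus an independent uniform element of $\{0,\dots,m-1\}$, so
\begin{equation}\label{eq:blur}
  H(r_w)\le H(\bar r_w)\le H(r_w)+\log m .
\end{equation}
At a gate $g$ we have $\bar r_a+\bar r_b=\bar r_u+\bar r_\ell$ by Lemma~\ref{lem:conserve}. The definition of $E$ then gives
\[
 H(\bar r_a)+H(\bar r_b)-H(\bar r_u)-H(\bar r_\ell)
 =\sum_j E\bigl(\bar r_a(j),\bar r_b(j)\bigr)-\sum_j E\bigl(\bar r_u(j),\bar r_\ell(j)\bigr).
\]
The first sum is at most $2$, since $E(x,y)\le x+y$.
As $E$ is monotone, homogeneous and superadditive,
\[
 E\bigl(\bar r_u(j),\bar r_\ell(j)\bigr)\ \ge\ \frac1m\sum_{k=j-m+1}^{j-1}E\bigl(r_u(k),r_\ell(k+1)\bigr).
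\]
Each $k$ occurs here for $m-1$ values of $j$, so the second sum is at least $(1-1/m)V(g)$.
Summing over all gates with \eqref{eq:telescope}, we get
\[
 \sum_{\text{inputs }w}H(\bar r_w)-\sum_{\text{outputs }w}H(\bar r_w)\ \le\ 2\,s(c)-\Bigl(1-\frac1m\Bigr)V(c).
\]
On an input wire $r_w$ is uniform on $[n]$. By \eqref{eq:blur}, the left side is therefore at least $J(c)-n\log m$.
\end{proof}

For $m=1$ the lemma gives only $s(n)\ge\frac12 n\log n$. The rest of our bound comes from a lower bound on $V(c)$.

\section{Sensitivities}\label{sec:sens}

An input wire reacts to a change in only one channel.
An output of a sorting network, when the number of ones is just below its threshold, reacts to every additional one.
We now study how a network can pass from the first behavior to the second.

\begin{definition}[Sensitivities]
If $f_w(S)=0$, the \emph{upward sensitivity} of $w$ at $S$ is
\[
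 p_w(S)=\frac{|\{\,j\notin S\mid f_w(S\cup\{j\})=1\,\}|}{n-|S|}.
\]
If $f_w(T)=1$, the \emph{downward sensitivity} of $w$ at $T$ is
\[
 q_w(T)=\frac{|\{\,j\in T\mid f_w(T\setminus\{j\})=0\,\}|}{|T|}.
\]
\end{definition}

Both are positive when $w$ carries the step $(S,T)$.
The steps carried by $w$ that start at $S$ have total weight $\pi(S)p_w(S)$, and those that end at $T$ have total weight $\pi(T)q_w(T)$.
By Lemma~\ref{lem:steps},
\begin{equation}\label{eq:flux}
 r_w(k)=\sum_{\substack{|S|=k-1\\ f_w(S)=0}}\pi(S)\,p_w(S)=\sum_{\substack{|T|=k\\ f_w(T)=1}}\pi(T)\,q_w(T).
\end{equation}

\begin{lemma}[Monotonicity of Sensitivities]\label{lem:mono}
Let $S\subseteq T$.
If $f_w(T)=0$, then $p_w(S)\le p_w(T)$.
If $f_w(S)=1$, then $q_w(T)\le q_w(S)$.
\end{lemma}

\begin{proof}
Suppose $f_w(T)=0$ and $f_w(S\cup\{j\})=1$.
Monotonicity of $f_w$ gives $j\notin T$ and $f_w(T\cup\{j\})=1$.
So every $j$ counted by $p_w(S)$ is counted by $p_w(T)$, whose denominator is no larger.
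Likewise, if $f_w(S)=1$ and $f_w(T\setminus\{j\})=0$, then $j\in S$ and $f_w(S\setminus\{j\})=0$, and we have $|S|\le|T|$.
\end{proof}

\begin{lemma}[Sensitivities at a Gate]\label{lem:gate}
At each gate the following identities hold:
\[
\begin{array}{ll}
 p_u=p_a+p_b & \text{on sets of state }00,\\
 q_\ell=q_a+q_b & \text{on sets of state }11,\\
 q_u=q_a\ \text{ and }\ p_\ell=p_b\quad & \text{on sets of state }10,\\
 q_u=q_b\ \text{ and }\ p_\ell=p_a & \text{on sets of state }01.
\end{array}
\]
\end{lemma}

\begin{proof}
A step starting in state $00$ is carried by $u$ exactly if it is carried by $a$ or by $b$, and by Lemma~\ref{lem:conserve} it is never carried by both.
The same holds for $\ell$ and a step ending in state $11$.
If $S$ has state $10$, then $f_u=f_a$ on all subsets of $S$, and $f_\ell=f_b$ on all supersets of $S$.
State $01$ is symmetric.
\end{proof}

\subsection{Bounding the Growth of Sensitivities}

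For each step it carries, a gate thus leaves one sensitivity unchanged and may increase the other.
We record this growth in a potential.

\begin{definition}[Sensitivity Potentials]
For $\alpha>0$ and a wire $w$, let
\[
 \Psi_\alpha(w)=\sum_{(S,T)\text{ carried by }w}\omega(S,T)\,\log\frac{p_w(S)+\alpha\,q_w(T)}{1+\alpha}.
\]
For $x,y\ge0$, let
\[
 \Gamma_\alpha(x,y)=x\log\Bigl(1+\frac{y}{\alpha x+y}\Bigr)+y\log\Bigl(1+\frac{\alpha x}{\alpha x+y}\Bigr),
\]
with $\Gamma_\alpha(0,0)=0$.
\end{definition}

The idea of the next lemma is as follows.
A step $(S,T)$ that passes from $a$ to $u$ gains sensitivity only if $b$ is sensitive at $S$.
In that case $b$ is still sensitive at $T$, which forces $\ell$ to carry steps of the next level.

\begin{lemma}[Sensitivity Growth]\label{lem:growth}
For every gate and every $\alpha>0$,
\[
 \Psi_\alpha(u)+\Psi_\alpha(\ell)-\Psi_\alpha(a)-\Psi_\alpha(b)\ \le\ \sum_{k\in\mathbb Z}\Gamma_\alpha\bigl(r_u(k),r_\ell(k+1)\bigr).
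\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:conserve}, the left side is a sum over the steps $e$ carried by $u$ or $\ell$.
Each contributes $\omega(e)$ times the difference between the logarithms on its outgoing and its incoming wire.
Fix $k$ and put $x=r_u(k)$ and $y=r_\ell(k+1)$.
Let $\mathcal U$ be the set of steps of level $k$ carried by $u$, and $\mathcal L$ the set of steps of level $k+1$ carried by $\ell$.
These sets have total weights $x$ and $y$.
It suffices to show that together they contribute at most $\Gamma_\alpha(x,y)$.
We will use the Cauchy--Schwarz inequality in the form
\begin{equation}\label{eq:cs}
 \frac1{X+Y}\le\frac{\theta^2}{X}+\frac{(1-\theta)^2}{Y}\qquad(X,Y>0,\ 0\le\theta\le1).
\end{equation}

\emph{The steps in $\mathcal U$.}
We may assume $x>0$, as otherwise there are none.
If $e=(S,T)\in\mathcal U$ is carried by $a$, then $S$ has state $00$ and $T$ has state $10$.
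By Lemma~\ref{lem:gate}, $e$ contributes $\omega(e)\log(1+\gamma(e))$, where
\[
 \gamma(e)=\frac{p_b(S)}{p_a(S)+\alpha\,q_a(T)}
 \ \le\ \theta^2\,\frac{p_b(S)}{p_a(S)}+\frac{(1-\theta)^2}{\alpha}\,\frac{p_b(T)}{q_a(T)}.
\]
The inequality follows from \eqref{eq:cs} and from $p_b(S)\le p_b(T)$ (Lemma~\ref{lem:mono}).
For a step carried by $b$, the same holds with $a$ and $b$ exchanged.
We multiply by $\omega(e)$ and sum the two ratios on the right separately.

For the first ratio, group the steps by $S$.
Those carried by $a$ have weight $\pi(S)p_a(S)$, so they add at most $\pi(S)p_b(S)$.
Those carried by $b$ add at most $\pi(S)p_a(S)$.
Together this is at most $\pi(S)p_u(S)$, and by \eqref{eq:flux} the sum over all $S$ is at most $x$.

For the second ratio, group the steps by $T$.
If $T$ has state $10$, they have weight $\pi(T)q_a(T)$, so they add at most $\pi(T)p_b(T)=\pi(T)p_\ell(T)$.
If $T$ has state $01$, they likewise add at most $\pi(T)p_\ell(T)$.
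In both cases $|T|=k$ and $f_\ell(T)=0$, so by \eqref{eq:flux} the sum over all $T$ is at most $y$.

Choosing $\theta=y/(\alpha x+y)$, we obtain
\[
 \sum_{e\in\mathcal U}\omega(e)\gamma(e)\ \le\ \theta^2x+\frac{(1-\theta)^2}{\alpha}\,y=\frac{xy}{\alpha x+y}.
\]
By concavity of the logarithm, $\mathcal U$ contributes at most $x\log\bigl(1+y/(\alpha x+y)\bigr)$.

\emph{The steps in $\mathcal L$.}
We may assume $y>0$.
If $e=(S,T)\in\mathcal L$ is carried by $b$, then $S$ has state $10$ and $T$ has state $11$.
It contributes $\omega(e)\log(1+\gamma(e))$, where now
\[
 \gamma(e)=\frac{q_a(T)}{q_b(T)+p_b(S)/\alpha}
 \ \le\ \theta^2\,\frac{q_a(T)}{q_b(T)}+\alpha(1-\theta)^2\,\frac{q_a(S)}{p_b(S)}
\]
by \eqref{eq:cs} and $q_a(T)\le q_a(S)$.
Steps carried by $a$ are symmetric.
Grouped by $T$, the first ratio adds at most $\pi(T)q_\ell(T)$ for each $T$ of size $k+1$ and state $11$, hence at most $y$ in total.
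Grouped by $S$, the second ratio adds at most $\pi(S)q_u(S)$ for each $S$ of size $k$ and state $10$ or $01$, hence at most $x$ in total.
Choosing $\theta=\alpha x/(\alpha x+y)$, we obtain
\[
 \sum_{e\in\mathcal L}\omega(e)\gamma(e)\ \le\ \theta^2y+\alpha(1-\theta)^2x=\frac{\alpha xy}{\alpha x+y}.
\]
Thus $\mathcal L$ contributes at most $y\log\bigl(1+\alpha x/(\alpha x+y)\bigr)$.
\end{proof}

\subsection{Comparing Growth and Overlap}

It remains to bound $\Gamma_\alpha$ by a multiple of $E$.
We get a better constant by averaging over $\alpha=3$ and $\alpha=1/3$ than from the symmetric choice $\alpha=1$.

\begin{lemma}[Comparison with Entropy]\label{lem:compare}
For all $x,y\ge0$,
\[
 \tfrac12\bigl(\Gamma_3(x,y)+\Gamma_{1/3}(x,y)\bigr)\ \le\ \tfrac{25}{44}\,E(x,y).
\]
\end{lemma}

\begin{proof}
By homogeneity we may take $x=(1+\delta)/2$ and $y=(1-\delta)/2$ with $|\delta|\le1$. Put $z=\delta^2$.
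For $|t|\le1$ define
\[
 F(t)=x\ln(1+t\delta)+y\ln(1-t\delta)=\sum_{j\ge1}\Bigl(\frac{t^{2j-1}}{2j-1}-\frac{t^{2j}}{2j}\Bigr)z^j .
\]
Then $E\ln 2=\ln2-F(1)$, and
\begin{align*}
 (\Gamma_3+\Gamma_{1/3})\ln2
 &=x\ln\frac{(3x+2y)(x+6y)}{(3x+y)(x+3y)}+y\ln\frac{(6x+y)(2x+3y)}{(3x+y)(x+3y)}\\
 &=x\ln\frac{(5+\delta)(7-5\delta)}{4(4-z)}+y\ln\frac{(7+5\delta)(5-\delta)}{4(4-z)}\\
 &=\ln\tfrac{35}{16}+F\bigl(\tfrac15\bigr)+F\bigl(-\tfrac57\bigr)-\ln\bigl(1-\tfrac z4\bigr).
\end{align*}
We have to show that $D(z)=\bigl(\frac{25}{22}E-\Gamma_3-\Gamma_{1/3}\bigr)\ln2$ is nonnegative on $[0,1]$.
The formulas above give $D(z)=\sum_{j\ge0}d_jz^j$ with $d_0=\frac{25}{22}\ln2-\ln\frac{35}{16}$ and, for $j\ge1$,
\[
 d_j=\frac{(5/7)^{2j-1}}{2j-1}+\frac{(5/7)^{2j}}{2j}
 -\Bigl(\frac{5^{1-2j}}{2j-1}-\frac{5^{-2j}}{2j}\Bigr)-\frac1{j\,4^j}-\frac{25/22}{2j(2j-1)} .
\]
The series converges absolutely on $[0,1]$.
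At $z=1$ one of $x,y$ is zero, so $\sum_j d_j=D(1)=0$.
With an error below $10^{-5}$, the first coefficients are
\[
 d_0\approx0.00491,\quad d_1\approx-0.02879,\quad d_2\approx0.05834,\quad d_3\approx0.01618,\quad d_4\approx0.00075 .
\]
For $j\ge5$ we have $d_j<0$, because
\[
 2j(2j-1)\,d_j\ \le\ 4j\,(5/7)^{2j-1}-\tfrac{25}{22}\ \le\ 20\,(5/7)^9-\tfrac{25}{22}\ <\ 0 .
\]
As $d_3,d_4>0$, it follows that $d_jz^j\ge d_jz^5$ for every $j\ge3$.
Put $\sigma=d_0+d_1+d_2>0$. Then $\sum_{j\ge3}d_jz^j\ge-\sigma z^5\ge-\sigma z^3$, and hence
\begin{align*}
 D(z)\ \ge\ d_0+d_1z+d_2z^2-\sigma z^3
 &=(1-z)\bigl(d_0+(d_0+d_1)z+\sigma z^2\bigr)\\
 &\ge(1-z)\bigl(0.0048-0.024\,z+0.034\,z^2\bigr).
\end{align*}
The last quadratic is positive, since $0.024^2=0.000576$ is less than $4\cdot0.0048\cdot0.034=0.0006528$.
\end{proof}

Evaluating the potential at both ends of the network now bounds the total overlap from below.

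\begin{lemma}[Unavoidable Overlap]\label{lem:overlap}
Every comparator network $c$ on $n\ge 2$ channels satisfies
\[
 V(c)\ \ge\ 1.76\,\bigl(J(c)-2n\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Psi=\frac12(\Psi_3+\Psi_{1/3})$.
A step with sensitivities $p$ and $q$ enters $\Psi$ with its weight times
\[
 G(p,q)=\tfrac12\log\frac{(p+3q)(3p+q)}{16}.
\]
From $16pq\le(p+3q)(3p+q)\le4(p+q)^2$ we get
\[
 \tfrac12(\log p+\log q)\ \le\ G(p,q)\ \le\ \log\frac{p+q}2 .
\]

Let $w$ be an input wire.
Its steps of level $k$ have total weight $1/n$, and each has $p=1/(n-k+1)$ and $q=1/k$.
Since $(n+1)^n/n!=\prod_{k=1}^n(1+1/k)^k\le e^n$, we get
\begin{align*}
 \Psi(w)\le\frac1n\sum_{k=1}^n\log\frac{n+1}{2k(n-k+1)}
 &=\log\frac{n+1}2-\frac2n\log n!\\
 &\le\log\frac{e^2}{2(n+1)}\ \le\ 2-\log n .
\end{align*}

Let $w$ be an output wire.
The numbers $\pi(S)$ with $|S|=k-1$ form a probability distribution.
Extend $p_w$ by zero to the sets with $f_w(S)=1$.
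Convexity of $t\log t$ and \eqref{eq:flux} give, for the steps of level $k$ carried by $w$,
\[
 \sum_{(S,T)}\omega(S,T)\log p_w(S)=\sum_{|S|=k-1}\pi(S)\,p_w(S)\log p_w(S)\ \ge\ r_w(k)\log r_w(k).
\]
Grouping by $T$ gives the same bound with $q_w(T)$ in place of $p_w(S)$.
Summing over $k$, we get $\Psi(w)\ge-H(r_w)$.

For $\Phi=\Psi$, the right side of \eqref{eq:telescope} is therefore at least $J(c)-2n$.
By Lemmas~\ref{lem:growth} and~\ref{lem:compare}, the left side is at most $\frac{25}{44}V(c)$, and $44/25=1.76$.
\end{proof}

\section{Bounding $s(n)$}\label{sec:bound}

We can now prove the bound for arbitrary comparator networks.

\begin{theorem}[The Rank Information Bound]\label{thm:general}
Every comparator network $c$ on $n\ge2$ channels has size
\[
 s(c)\ \ge\ 1.38\,J(c)-\tfrac12\,n\log\log n-3n .
\]
\end{theorem}

\begin{proof}
Take $m=\lfloor\log n\rfloor\ge1$.
As $J(c)\le n\log n$, we have $(J(c)-2n)/m\le n$.
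Lemmas~\ref{lem:cost} and~\ref{lem:overlap} give
\begin{align*}
 2\,s(c)&\ge J(c)+1.76\Bigl(1-\frac1m\Bigr)\bigl(J(c)-2n\bigr)-n\log m\\
 &\ge J(c)+1.76\,\bigl(J(c)-3n\bigr)-n\log\log n\\
 &\ge 2.76\,J(c)-n\log\log n-6n .\qedhere
\end{align*}
\end{proof}

\begin{theorem}[Size of Sorting Networks]\label{thm:main}
For all $n\ge2$,
\[
 s(n)\ \ge\ 1.38\,n\log n-\tfrac12\,n\log\log n-3n .
\]
\end{theorem}

\begin{proof}
Each output of a sorting network $c$ always holds the same rank, so $J(c)=n\log n$. Apply Theorem~\ref{thm:general}.
\end{proof}

For comparison, iterating Van Voorhis's inequality from $s(12)=39$ gives the lower bound $n\lceil\log n\rceil-2^{\lceil\log n\rceil}+7$, which is at most $n\log n-0.91\,n+7$.
Theorem~\ref{thm:main} exceeds this for every $n\ge1024$.

\subsection{Approximate Sorting}

Like the bound of \cite{KLMPSS}, ours tolerates errors in the output.

\begin{corollary}[Size of Approximate Sorting Networks]
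Let $t\ge0$ be an integer and let $c$ be a comparator network on $n\ge2$ channels.
Suppose that, on a uniformly random permutation, the expected number of values that end more than $t$ positions from their sorted position is at most $\varepsilon n$.
Then
\[
 s(c)\ \ge\ 1.38\,n\bigl((1-\varepsilon)\log n-\log(2t+1)\bigr)-\tfrac12\,n\log\log n-5n .
\]
\end{corollary}

\begin{proof}
Let $\varepsilon_w$ be the probability that the value on the output $w$ is more than $t$ positions from its sorted position.
Conditioning on whether this happens gives $H(r_w)\le1+\log(2t+1)+\varepsilon_w\log n$.
Sum over the outputs, use $\sum_w\varepsilon_w\le\varepsilon n$, and apply Theorem~\ref{thm:general}.
\end{proof}

In particular, $(1.38-o(1))\,n\log n$ comparators are needed to sort all but a fraction $o(1)$ of the permutations.
For that task, about $3.72\,n\log n$ comparators suffice by a construction of Leighton and Plaxton \cite{LP}.

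\subsection{A Limit for the Rank Information Bound}

The \emph{butterfly} on $n=2^d$ channels is empty for $d=0$.
For $d\ge1$ it consists of a butterfly on each half of the channels, followed by a comparator on the channels $i$ and $i+n/2$ for each $i\le n/2$.
Its size is $\frac12n\log n$.

\begin{lemma}[Rank Information of the Butterfly]\label{lem:butterfly}
The butterfly $c$ satisfies $J(c)\ge(2-\log e)\,s(c)$.
\end{lemma}

\begin{proof}
Give the network independent uniform inputs from $[0,1]$, and let $h(w)$ be the differential entropy of the value on $w$.
On input wires $h(w)=0$.
The two inputs of each gate are independent and have a common distribution function $P$, which is a polynomial.
Its outputs thus have the densities $2PP'$ and $2(1-P)P'$, and substituting $t=P$ gives
\[
 h(a)+h(b)-h(u)-h(\ell)=2\int_0^1 2t\log(2t)\,dt=2-\log e .
\]
By \eqref{eq:telescope}, the sum of $-h(w)$ over all outputs is $(2-\log e)\,s(c)$.

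The sorted sequence of the inputs is independent of their relative order.
Hence the value on $w$ arises from the rank on $w$ by a fixed random map, which sends $k$ to the $k$-th largest of $n$ independent uniform values.
This map takes the uniform distribution on $[n]$ to the uniform distribution on $[0,1]$.
Relative entropy does not increase under a random map, so $\log n-H(r_w)\ge-h(w)$.
\end{proof}

Consequently, even with an arbitrary error term $o(n\log n)$, the constant in Theorem~\ref{thm:general} cannot exceed $1/(2-\log e)=1.794\ldots$.

\section{Conclusion}

A sorting network has to concentrate the rank distribution on each output, and it has to raise the sensitivities from about $1/n$ to $1$.
We showed that the second task can only be done by comparators whose outputs overlap, and that overlap slows down the first task.
This raises the leading constant in the lower bound for $s(n)$ from $1.12$ to $1.38$.

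\subsection{Future Work}

The best constant in Theorem~\ref{thm:general} lies between $1.38$ and $1/(2-\log e)$.
We conjecture that the upper value is the right one, but we have not been able to prove it.
An informal calculation suggests that replacing $G$ by another function of $p$ and $q$ cannot take our argument beyond about $1.385$.
One source of loss is that Lemma~\ref{lem:growth} uses only those steps of $\ell$ that begin where a step of $u$ ends.

The true growth of $s(n)$ remains open.
Our proof uses only the behavior of a network on random inputs, so by \cite{LP} a constant above about $3.72$ would require an argument that depends on every input being sorted.

\end{document}
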